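\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}

\def\Z{{\mathbf Z}}
\def\N{{\mathbf N}}
\def\R{{\mathbf R}}
\def\Q{{\mathbf Q}}
\def\C{{\mathbf C}}
\def\T{{\mathbf T}}
\def\F{{\mathbf F}}
\def\E{{\mathbf E}}
\def\M{{\mathcal M}}
\def\J{{\mathcal J}}
\def\D{{\mathcal D}}
\def\PP{{\mathcal P}}
\def\eps{\varepsilon}
\def\Rank{\mathop{\rm Rank}}

\title{Powers of mixing automorphisms have all possible spectral multiplicities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every unitary operator $U$ on a separable Hilbert space we find a mixing
automorphism $T$ such that $T^n$ and $U^n$ have the same set of spectral
multiplicities for all $n\ge1$. The rank of $T$ is the least possible: it equals the
maximal multiplicity $mm(U)$. It follows that a sequence of positive integers $m(n)$
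has the form $mm(T^n)$ with $T$ mixing if and only if $m(n)\le m(kn)\le k\,m(n)$ for all
$k,n$. This extends Ryzhikov's theorem on the powers of weakly mixing automorphisms,
confirms his conjecture that the examples can be made mixing, and solves two of his
problems on the growth of $mm(T^n)$.
\end{abstract}

\section{Introduction}

Let $U$ be a unitary operator on a non-zero separable Hilbert space. We write
$\M(U)\subset\N\cup\{\infty\}$ for the set of essential values of its multiplicity
function and put $mm(U)=\sup\M(U)$. If $\M(U)=\{m\}$, the spectrum is homogeneous and we
write $hm(U)=m$. An automorphism $T$ of a non-atomic Lebesgue probability space $(X,\mu)$
is identified with the operator $Tf=f\circ T$ on the space $L_2^0$ of complex functions
with zero mean. It is mixing if $T^n\to0$ weakly. We have $\Rank(T)\le r$ if any finite
family of sets can be approximated arbitrarily well by unions of levels of $r$ disjoint
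Rokhlin towers. By Chacon's theorem [Ch], $mm(T)\le\Rank(T)$.

Which sequences $\M(T),\M(T^2),\M(T^3),\dots$ occur? The closest earlier results are these.

(1) Ryzhikov [R1] found a weakly mixing rank-one $T$ such that $mm(T^n)=n$ and
$mm(T^{n+1})=1$ for infinitely many $n$, with $|\M(T^n)|$ unbounded. For any infinite set
of primes he also obtained a weakly mixing $T$ for which $hm(T^n)$ is the product of the
primes from this set that divide $n$. He conjectured that these results hold in the mixing
class, where he had examples with $mm(T^n)$ periodic.

(2) There are Gaussian examples with infinite multiplicity, for instance with
$\M(T^{3^k})=\{3^k,\infty\}$ [R2].

(3) The recent automorphism with simple Lebesgue spectrum [O1] is mixing and has
$hm(T^n)=n$.

The first term $\M(T)$ alone is the subject of the classical spectral multiplicity problem,
surveyed in [D2]. Mixing realizations of the sets containing 1 or 2 are given in [D1], and
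of the sets $\{m\}$ in [T2].

We prescribe the whole sequence, and show that it obeys no restrictions except those valid
for all unitary operators.

\medskip
{\bf Theorem.} {\it For every unitary operator $U$ on a non-zero separable Hilbert space
there is a mixing automorphism $T$ such that
$$\M(T^n)=\M(U^n)\quad\mbox{for all }n\ge1,\qquad \Rank(T)=mm(U).$$
In particular, $T$ has rank one if $U$ has simple spectrum.}
\medskip

In [R1] it was stated as a principle that the sequence $mm(H^n)$ of an ergodic automorphism
$H$ with discrete spectrum can be reproduced by a weakly mixing automorphism. The Theorem
replaces $H$ by any unitary operator, maximal multiplicities by sets of multiplicities,
and weak mixing by mixing. Applied to the examples in (1), it gives their conjectured
mixing versions. In Section 6 we describe all sequences $mm(T^n)$ explicitly and solve
Problems 5.1 and 5.2 of [R1].

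The proof is a category argument in Tikhonov's space of mixing automorphisms [T1]; compare
Bashtanov's theorem that rank one is generic there [B]. In Ageev's approach [Ag], followed
in [R1] and [T2], multiplicities are forced by relations in a group that contains $T$. We
impose relations on the correlations of a family of functions instead, and prove that
generically this family generates $L_2^0$.

Several ideas are borrowed. Random spacers go back to Ornstein [Or]. Lemma 3 uses additive
secret sharing, a standard device in cryptography. Repeated small biases that make a label
readable from the frequency appear, in another form, in [O1]. Sampling a polynomial on a
torus along segments whose frequencies are packed by a hypergraph matching is, to our
knowledge, an idea of [O2]. No result of [O1] or [O2] is used.

\section{Conditions (C1)--(C3) imply that $\M(T^n)=\M(U^n)$}

Put $\T=\R/\Z$ and $e(\theta)=\exp(2\pi\sqrt{-1}\,\theta)$. Inner products are linear in
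the first variable.

\medskip
{\bf LEMMA 1.} {\it For every $U$ there is a diagonal unitary operator $U_0$ on a separable
space such that $\M(U_0^n)=\M(U^n)$ for all $n\ge1$.}
\medskip

{\it Proof.} Take a probability measure $\nu$ on $\T$ that dominates the spectral type of
$U$ and is quasi-invariant under rational translations. Then $U$ is multiplication by
$e(\theta)$ in a direct integral over $\nu$, with fibres of dimension
$M(\theta)\in\{0,1,\dots,\infty\}$. Translating the arcs $[k/n,(k+1)/n)$ to $[0,1/n)$, we
see that $\M(U^n)$ is the set of non-zero essential values of
$$M_n(\theta)=\sum_{k=0}^{n-1}M(\theta+k/n).$$
Almost every coset of $\Q/\Z$ has the property that $M_n$ maps it into $\M(U^n)\cup\{0\}$
for all $n$. For each $n$ and each $m\in\M(U^n)$ choose such a coset on which $M_n$ takes
the value $m$. Let $U_0$ have the eigenvalue $e(\theta)$ with multiplicity $M(\theta)$ for
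each $\theta$ in the union of the chosen cosets. \hfill$\square$
\medskip

From now on $U$ is diagonal with entries $e(\omega_j)$, where $j$ runs over $\N$ or an
initial segment of it. Let $\Gamma\subset\T$ be the countable group generated by the
$\omega_j$ and $\Q/\Z$. Let $\Phi$ be the group of maps
$\phi(\theta)=\pm\theta+\gamma$, $\gamma\in\Gamma$. We consider three conditions on an
automorphism $T$, functions $f_j\in L_2^0$ and a finite measure $\sigma$ on $\T$.

\medskip
(C1) For all $j,k$ and $n\in\Z$,
$$\langle T^nf_j,f_k\rangle=\delta_{jk}\int e(n(\theta+\omega_j))\,d\sigma(\theta),
\qquad \langle T^nf_j,\bar f_k\rangle=0.$$

(C2) The functions $T^nf_j$ and $T^n\bar f_j$ span a dense subspace of $L_2^0$.

(C3) $\sigma\perp\phi_*\sigma$ for all $\phi\in\Phi\setminus\{\rm id\}$.

\medskip
{\bf LEMMA 2.} {\it Conditions {\rm(C1)--(C3)} imply that $\M(T^n)=\M(U^n)$ for all
$n\ge1$.}
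\medskip

{\it Proof.} By (C2), $\sigma\ne0$. By (C3), $\sigma$ is carried by a Borel set $C$ whose
images $\phi C$, $\phi\in\Phi$, are pairwise disjoint. By (C1) and (C2), $T^n$ is the
direct sum, over all $j$ and both signs, of the operators of multiplication by
$e(\pm n(\theta+\omega_j))$ in $L_2(C,\sigma)$. Since $1/n\in\Gamma$, each of these
functions is injective on $C$. Two of them coincide if the signs agree and
$n\omega_j=n\omega_k$, and have disjoint ranges otherwise. So the multiplicities of $T^n$
are the numbers $\#\{k:n\omega_k=n\omega_j\}$, as for $U^n$. \hfill$\square$

\section{Actions of finite groups, separation of spectra}

Let $Z_1,\dots,Z_D$ be square-integrable functions with zero mean, defined everywhere on a
probability space $X$. Put $Z_{-j}=\bar Z_j$ and $I=\{\pm1,\dots,\pm D\}$. We call the
family {\it white} if the functions $Z_j$, $j\in I$, are orthonormal. A white family is
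fixed throughout Sections 3 and 4.

In this section $G,H,K$ are finite vector spaces over $\F_3$, and $\zeta=e(1/3)$. The
characters of $G$ are $\zeta^\chi$, $\chi\in G^*$. Suppose that $G$ acts on a probability
space $\Omega$, preserving the measure, and that $\pi:\Omega\to X$ preserves the measure.
The components of $Z_j\circ\pi$ are the zero-mean functions
$$Z_{j,\chi}(z)=|G|^{-1}\sum_{g\in G}\zeta^{-\chi(g)}Z_j(\pi(gz)).$$
We call $(G,\Omega,\pi)$ a {\it model} if
$$\langle Z_{j,\chi},Z_{k,\chi}\rangle=\delta_{jk}\,\rho_j(\chi)
\qquad(j,k\in I,\ \chi\in G^*),$$
where the probability vectors $\rho_j$ are rearrangements of each other and $\rho_j(0)$
does not depend on $j$. Note that $\rho_{-j}(\chi)=\rho_j(-\chi)$. The trivial group acting
on $X$ is a model.

\medskip
{\bf Independent copies.} Given a model and a space $H$, let $A=G\times H$ act on the
product space $\Omega^H$: the element $(g,h)$ sends ${\bf z}=(z_{h'})_{h'}$ to
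$(gz_{h'+h})_{h'}$. For $a=(\chi,\eta)\in A^*$ put
$F_{j,a}({\bf z})=|H|^{-1}\sum_h\zeta^{-\eta(h)}Z_{j,\chi}(z_h)$. Then
\begin{equation}\label{exp}
Z_j(\pi(gz_h))=\sum_{a\in A^*}F_{j,a}({\bf z})\,\zeta^{a(g,h)}.
\end{equation}
Let $v_a$ be the random vector with coordinates $(|H|/\rho_j(\chi))^{1/2}F_{j,a}$, taken
over those $j\in I$ for which $\rho_j(\chi)>0$. The matrix $v_av_a^*$ is an $A$-invariant
function of $\bf z$, and its mean is the identity matrix. The central limit theorem gives
the following.

\medskip
(G) {\it For $\eta\ne0$ the law of $v_{(\chi,\eta)}$ depends only on $\chi$ and $|H|$, and
tends to the standard complex Gaussian law as $|H|\to\infty$. For linearly independent
$\eta,\eta'$ the joint law of $v_{(\chi,\eta)},v_{(\chi,\eta')}$ also depends only on
$\chi$ and $|H|$, and tends to the product of two such laws.}
\medskip

Indeed, $\eta$ and $(\eta,\eta')$ take each of their values equally often, and the
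functions $\zeta^{2\eta}$, $\zeta^{2\eta'}$, $\zeta^{\eta\pm\eta'}$ have zero sum over $H$.

\medskip
{\bf LEMMA 3.} {\it For every $\eps>0$ there is a model such that
$\sum_\chi\sqrt{\rho_j(\chi)\rho_k(\chi)}<\eps$ for all $j\ne k$ in $I$.}
\medskip

{\it Proof.} From any model we construct a new one in which each of these sums is reduced
by a factor, less than 1, that depends only on $D$. The lemma follows by iteration.

{\bf Step 1. Labels.} By compactness there is $c=c(D)\in(0,1)$ such that
$\E|v^*Qv|\ge2c\|Q\|$ for a standard complex Gaussian vector $v$ of dimension at most $2D$
and every Hermitian matrix $Q$. Take $H\ne0$ so large that
$$\E|v_a^*Qv_a|\ge c\|Q\|\quad\mbox{for all $Q$ and all $a=(\chi,\eta)$ with }\eta\ne0.$$
This is possible by (G): otherwise apply Fatou's lemma to a convergent sequence of
matrices $Q$ of norm one.

Fix such an $a$. The matrices $\E[\psi\,v_av_a^*]$, where $\psi$ is a Borel function of
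$v_av_a^*$ with values in $[-1,1]$, form a compact convex set with support function
$Q\mapsto\E|v_a^*Qv_a|$. So this set contains all Hermitian matrices of trace norm at most
$c$. Put $\lambda=c/(4D)$. For $i\in I$ choose $\psi_i$ with $|\psi_i|\le1/(4D)$ such that
$\E[\psi_i\,v_av_a^*]$ is $\lambda$ times the projection to the $i$-th coordinate. If $v_a$
has no such coordinate, take $\psi_i=0$. The functions
$$\kappa_{a,i}=\frac1{2D}+\psi_i-\frac1{2D}\sum_{i'\in I}\psi_{i'}\qquad(i\in I)$$
are non-negative and $A$-invariant, their sum is 1, and
\begin{equation}\label{bias}
\E\big[\kappa_{a,i}F_{j,a}\bar F_{k,a}\big]=\delta_{jk}\frac{\rho_j(\chi)}{|H|}\,p_j(i),
\qquad p_j(i)=\frac{1-\lambda}{2D}+\lambda\delta_{ij}.
\end{equation}
For $a=(\chi,0)$ put $\kappa_{a,i}=1/(2D)$. Then (\ref{bias}) holds with $1/(2D)$ in place
of $p_j(i)$.

Let $A^+$ contain one element of each pair $\{a,-a\}\subset A^*\setminus\{0\}$. Given
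$\bf z$, draw independent labels $i_b\in I$, $b\in A^+$, with probabilities
$\kappa_{b,i}({\bf z})$.

{\bf Step 2. Sharing the labels.} Regard $I$ as a subset of some space $\F_3^n$. Given
$\bf z$ and the labels, draw for each $b\in A^+$, independently, vectors
$$t_{b,u}\in\F_3^n\qquad(u\in A,\ b(u)=1),$$
uniformly subject to $\sum_ut_{b,u}=i_b$. Let $K$ be the vector space of all arrays
$(t_{b,u})_{b,u}$, with no constraint on the sums. We identify $K^*$ with $K$ by the dot
product. For $a\in A^*$ put
$$y_a(t)=(a(u)\,t_{b,u})_{b,u}\in K.$$
Let $a\ne0$. If $b\ne\pm a$, then $a$ and $b$ are linearly independent. Hence $a$ vanishes
on exactly one third of the $u$ with $b(u)=1$, and the remaining $t_{b,u}$ are independent
and uniform, whatever $i_b$ is. If $b=\pm a$, the $b$-th block of $y_a(t)$ is
$\pm(t_{b,u})_u$, which determines $i_b$. Thus, given $\bf z$ and all labels, $y_a(t)$ is
uniform on a set $Y_{a,i}$ that depends only on $a$ and on the label $i$ of the pair
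$\pm a$. For fixed $a$ these sets are disjoint. Their cardinality $Y$ depends neither on
$a\neq0$ nor on $i$.

{\bf Step 3. The new model.} Give $\Omega'=\Omega^H\times K$ the law of $({\bf z},t)$, and
put $\pi'({\bf z},t)=\pi(z_0)$. Let $(w,k)\in G'=A\times K$ fix $t$ and act on $\bf z$ by
the element
$$w+\sum_{b,u}(t_{b,u}\cdot k_{b,u})\,u\ \in A.$$
This action preserves the measure, because the conditional law of $t$ is an $A$-invariant
function of $\bf z$. The value of $a$ on the displayed element is $a(w)+y_a(t)\cdot k$. So,
by (\ref{exp}), the component of $Z_j\circ\pi'$ at $(a,y)$ is
$F_{j,a}({\bf z})\,{\bf 1}_{\{y_a(t)=y\}}$.

By Step 2, (\ref{bias}) and the identity $F_{j,-a}=\bar F_{-j,a}$, these components are
orthogonal for different $j$. Moreover, for $a=(\chi,\eta)\ne0$ and $y\in Y_{a,i}$,
$$\rho'_j(a,y)=\frac{\rho_j(\chi)}{|H|\,Y}\times
\begin{cases}p_{\pm j}(i),&\eta\ne0,\ \pm a\in A^+,\\ 1/(2D),&\eta=0.\end{cases}$$
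Also $\rho_j'(0,0)=\rho_j(0)/|H|$, and all other values are zero. The list of these values
does not depend on $j$, so we have a model. The number
$\vartheta=\sum_i\sqrt{p_j(i)p_k(i)}<1$, $j\ne k$, depends only on $D$, and
$$\sum\sqrt{\rho'_j\rho'_k}
=\Big(\vartheta+\frac{1-\vartheta}{|H|}\Big)\sum\sqrt{\rho_j\rho_k}
\le\frac{1+2\vartheta}3\sum\sqrt{\rho_j\rho_k}.$$
The lemma is proved. \hfill$\square$
\medskip

We now pass to a single orbit, and then to a torus.

\medskip
{\bf LEMMA 4.} {\it For every $\eps>0$ there are a measurable map $\pi:\T^m\to X$ and
polynomials
$$Q_j(x)=\sum_{s=1}^Sc_{j,s}\,e(a_{j,s}\cdot x),\qquad 1\le j\le D,$$
with $\|Z_j\circ\pi-Q_j\|_2<\eps$, such that the moduli $c_s=|c_{j,s}|$ do not depend on
$j$, $\sum c_s^2=1$, and the $DS$ vectors $a_{j,s}\in\Z^m\setminus\{0\}$ are pairwise
non-proportional.}
\medskip

{\it Proof.} Call trigonometric polynomials $Q_1,\dots,Q_D$ on a compact abelian group
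{\it balanced} if the $2D$ polynomials $Q_j,\bar Q_j$ have disjoint sets of frequencies,
and the list of moduli of the coefficients of $Q_j$ does not depend on $j$, up to order.
The zero frequency cannot occur in such polynomials.

Apply Lemma 3 with a small $\eps_0$, and call the map of the model $\pi_0$. The sets
$$\Delta_j=\{\chi:\rho_j(\chi)>\rho_k(\chi)\mbox{ for all }k\ne j\},\qquad j\in I,$$
are disjoint, $\Delta_{-j}=-\Delta_j$, and $\rho_j(\Delta_j)\ge1-2D\eps_0$. For
$1\le j\le D$ enumerate $G^*$ as $\chi_{j,1},\chi_{j,2},\dots$ so that
$\varrho_l=\rho_j(\chi_{j,l})$ does not depend on $j$. Call $l$ good if
$\chi_{j,l}\in\Delta_j$ for all $1\le j\le D$. The sum of the other $\varrho_l$ is at most
$2D^2\eps_0$.

Take a random ${\bf z}\in\Omega^H$ and let $|H|\to\infty$. The limits below are in
probability. By Parseval's identity and the law of large numbers,
\begin{equation}\label{lln}
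\sum_\eta|F_{j,(\chi_{j,l},\eta)}|^2=|H|^{-1}\sum_h|Z_{j,\chi_{j,l}}(z_h)|^2\to\varrho_l.
\end{equation}
Let $l$ be good. By (G) and Chebyshev's inequality, the empirical law of the numbers
$|H|^{1/2}|F_{j,(\chi_{j,l},\eta)}|$, $\eta\in H^*$, tends to the law of
$\sqrt{\varrho_l}\,|v|$, where $v$ is a standard complex Gaussian variable. The second
moments converge by (\ref{lln}), so the quantile functions converge in $L_2(0,1)$. The
limit does not depend on $j$. Hence the sorted lists
$(|F_{j,(\chi_{j,l},\eta)}|)_\eta$ for different $j$ are at $\ell_2$-distance $o(1)$.

Fix a large $H$ and a typical $\bf z$. Delete from (\ref{exp}) the terms whose $l$ is not
good, and replace the moduli in each remaining sorted list by those for $j=1$. We get
balanced polynomials on $A$ within $2D\sqrt{\eps_0}$ of the functions
$(g,h)\mapsto Z_j(\pi_0(gz_h))$.

Compose everything with the measure-preserving map
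$$\tau:\T^A\to A,\qquad \tau(x)=\sum_{u\in A}\lfloor3x_u\rfloor\,u.$$
The function $w(\theta)=\zeta^{\lfloor3\theta\rfloor}$ has its frequencies in $1+3\Z$, and
$\hat w(1)\ne0$. For $a\ne0$ the function $\zeta^{a(\tau x)}=\prod_uw(x_u)^{a(u)}$ is a
product of exactly $2|A|/3$ factors $w$ or $\bar w$ in different variables. Its frequencies
are congruent to $(a(u))_u$ modulo 3, so different $a$ give disjoint sets of frequencies.

Delete the frequencies with no coordinate equal to $\pm1$. This part of
$\zeta^{a\circ\tau}$ has squared norm $(1-|\hat w(1)|^2)^{2|A|/3}$, which is small because
$H$ is large. Delete also the frequencies having a coordinate whose modulus exceeds a large
bound. The list of moduli of the remaining coefficients does not depend on $a\ne0$. We
therefore obtain balanced polynomials on $\T^A$, all of whose frequencies are primitive
vectors. Two primitive vectors are proportional only if they agree up to sign, and balance
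excludes this. Finally, divide the polynomials by their common norm, which is close to 1.
\hfill$\square$

\section{Words with shifted spectra, towers}

A word in the alphabet $X$ determines $D$ trigonometric polynomials, one for each $Z_j$. We
show that their moduli can be made close to prescribed translates of a single function. By
the support of a function we mean the set where it is non-zero, up to a null set.

\medskip
{\bf LEMMA 5.} {\it Let $B\subset\T$ be finite and $\eps>0$. There are an integer
$P>1/\eps$ and a function $q\ge0$ on $\T$, $\|q\|_2=1$, with the following properties.

{\rm(a)} The $2|B|$ functions $q(\pm\theta-\beta)$, $\beta\in B$, have disjoint supports.

{\rm(b)} $|\int q(\theta)^2e(n\theta)\,d\theta|<\eps$ for all $n\ne0$.

{\rm(c)} For any $\beta_1,\dots,\beta_D\in B$ there are $x_0,\dots,x_{P-1}\in X$ such that
$$W_j(\theta)=P^{-1/2}\sum_{n=0}^{P-1}Z_j(x_n)e(-n\theta)\quad\mbox{satisfies}\quad
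\big\|\,|W_j|-q(\cdot-\beta_j)\big\|_2<\eps\qquad(1\le j\le D).$$}

We use the matching theorem of Pippenger and Spencer [PS]: {\it if, in a sequence of
$\kappa$-uniform hypergraphs with $\kappa$ fixed and the number of vertices tending to
infinity, all degrees are $(1+o(1))\Delta$ with $\Delta>0$, and any two vertices lie in
$o(\Delta)$ common edges, then there are families of disjoint edges covering all but a
fraction $o(1)$ of the vertices.}

\medskip
{\it Proof.} Apply Lemma 4 with a small $\eps_0$. Let $p\to\infty$ through primes, and put
$$N=\lfloor\eps_0p\rfloor,\qquad \D(\theta)=N^{-1/2}\sum_{t=0}^{N-1}e(-t\theta),\qquad
\D_0=\D\cdot{\bf 1}_{\{|\theta|\le\eps_0^{-3}/p\}}.$$
Since $|\D|^2\le1/(4N\theta^2)$ for $|\theta|\le1/2$, we have $\|\D-\D_0\|_2\le\eps_0$.
A translation by $\vartheta$ changes $\D$ by at most $2\pi N|\vartheta|$ in norm. Hence
\begin{equation}\label{dir}
\|\D(\cdot-\vartheta)-\D_0\|_2\le8\eps_0\qquad(|\vartheta|\le1/p).
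\end{equation}

{\bf Step 1. A sparse set of frequencies.} Include each element of
$\{1,\dots,S\}\times\F_p$ in a set $\Lambda$ independently with probability $\delta$, and
put $\Lambda_s=\{\xi:(s,\xi)\in\Lambda\}$. Attach to $(s,\xi)\in\Lambda$ the $2|B|$ arcs of
radius $\eps_0^{-3}/p$ centred at $\pm(\xi/p+\beta)$, $\beta\in B$. Call $(s,\xi)$
{\it isolated} if its arcs meet neither each other nor the arcs of other elements of
$\Lambda$.

For large $p$, only boundedly many elements have two of their own arcs meeting, and each
element can conflict with only boundedly many others. So the expected number of
non-isolated elements is at most $C\delta^2p+C$, where $C$ does not depend on $\delta,p$.
Fix $\delta\in(0,1)$ with $3C\delta\le\eps_0^2$. For large $p$, with probability at least
$1/2$,

\smallskip
(i) at most $\eps_0^2\delta p$ elements of $\Lambda$ are not isolated.
\smallskip

\noindent By Hoeffding's inequality, with probability tending to 1,

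\smallskip
(ii) $|\Lambda_s|\sim\delta p$ and
$\max_{0<n<p}|\sum_{\xi\in\Lambda_s}e(n\xi/p)|=o(p)$ for all $s$.
\smallskip

{\bf Step 2. Matching.} Given $\beta_1,\dots,\beta_D$, consider the $\kappa=DS$ affine forms
$$\ell_{j,s}(\alpha)=a_{j,s}\cdot\alpha-\lfloor p\beta_j\rfloor,\qquad\alpha\in\F_p^m.$$
For large $p$ their linear parts are pairwise linearly independent. We claim that, with
probability tending to 1,

\smallskip
(iii) there are $\alpha_0,\dots,\alpha_{R-1}\in\F_p^m$, $R\sim\delta p$, such that for each
$(j,s)$ the values $\ell_{j,s}(\alpha_k)$ are distinct elements of $\Lambda_s$.
\smallskip

Form a hypergraph with vertices $(j,s,\xi)$, $\xi\in\Lambda_s$. Each $\alpha$ with all
$\ell_{j,s}(\alpha)\in\Lambda_s$ gives the edge $\{(j,s,\ell_{j,s}(\alpha))\}_{j,s}$. All
edges come from the same number of vectors $\alpha$, so we may count vectors instead of
edges. Two vertices have at most $p^{m-2}$ vectors in common.

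For any $(j,s)$ and $\xi\in\F_p$, count the $\alpha$ in the hyperplane $\ell_{j,s}=\xi$
such that $\ell_{j',s'}(\alpha)\in\Lambda_{s'}$ for all $(j',s')\ne(j,s)$. If
$\xi\in\Lambda_s$, this is the degree of $(j,s,\xi)$. The difference of two of our forms is
non-constant, so it vanishes identically on at most one hyperplane. Thus, apart from $O(1)$
exceptional triples $(j,s,\xi)$, the other forms take distinct values at all but
$O(p^{m-2})$ points of the hyperplane. The mean count is then
$\delta^{\kappa-1}p^{m-1}+O(p^{m-2})$.

Adding or deleting one element of $\Lambda$ changes the count by at most $\kappa p^{m-2}$.
By the bounded differences inequality, a deviation greater than $p^{m-5/4}$ has probability
at most $2\exp(-2\sqrt p/(S\kappa^2))$. There are only $\kappa p$ triples. Deleting the
exceptional vertices changes the other degrees by $O(p^{m-2})$. So with probability tending
to 1 all remaining degrees are $(1+o(1))\delta^{\kappa-1}p^{m-1}$, and the matching theorem
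gives (iii).

Fix $\Lambda$ satisfying (i), (ii), and (iii) for all the finitely many choices of
$(\beta_j)$, with a common $R$.

{\bf Step 3. The function $q$.} Put $P=RN$ and
$$q_0(\theta)=R^{-1/2}\sum_{(s,\xi)\ \rm isolated}c_s|\D_0(\theta-\xi/p)|,\qquad
q=q_0/\|q_0\|_2.$$
Property (a) holds by isolation. By (i) and (ii), $\|q_0\|_2^2\ge1-2\eps_0^2-o(1)$. Also
$$q_0(\theta)^2\le R^{-1}\sum_{(s,\xi)\in\Lambda}c_s^2|\D(\theta-\xi/p)|^2.$$
The right side is a polynomial of degree less than $p$. By (ii) its integral is $1+o(1)$
and its other Fourier coefficients are uniformly $o(1)$. It differs from $q_0^2$ by
$O(\eps_0^2)$ in $L_1$. This gives $\|q_0\|_2=1+O(\eps_0^2)$ and, for small $\eps_0$,
property (b).

{\bf Step 4. The word.} Take independent uniform points $y_0,\dots,y_{R-1}\in\T^m$ and put
$$x_{kN+t}=\pi(y_k+t\alpha_k/p),\qquad0\le k<R,\quad0\le t<N.$$
Replacing $Z_j\circ\pi$ by $Q_j$ changes $W_j$ by a function whose mean squared norm is less
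than $\eps_0^2$. The result is
$$R^{-1/2}\sum_{k,s}c_{j,s}\,e(a_{j,s}\cdot y_k)\,e(-kN\theta)\,
\D(\theta-a_{j,s}\cdot\alpha_k/p).$$
In the term $(k,s)$ put $\xi=\ell_{j,s}(\alpha_k)$. Replace the last factor by
$\D_0(\theta-\xi/p-\beta_j)$ if $(s,\xi)$ is isolated, and by 0 otherwise. The random
variables $e(a_{j,s}\cdot y_k)$ are orthonormal. So by (\ref{dir}), (i) and (iii) this
change has mean squared norm at most $65\eps_0^2+o(1)$.

The new terms have disjoint supports. The modulus of their sum is $q_0(\theta-\beta_j)$
with $o(p)$ terms omitted, namely those not covered by the matching. The omitted terms have
total squared norm $o(1)$. Hence for some choice of the $y_k$ we have
$\sum_j\|\,|W_j|-q(\cdot-\beta_j)\|_2^2=O(D\eps_0^2)$, with an absolute constant. This
gives (c). \hfill$\square$
\medskip

The words will be written on towers separated by random spacers. For a vector function $F$
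on $\T$ put $F^\dagger(\theta)=\overline{F(-\theta)}$.

\medskip
{\bf LEMMA 6.} {\it Let $r,h\ge1$ and $L\ge2$ be integers. Put
$$b=\frac1{r(h+(L+1)/2)},\qquad\psi(\theta)=\frac1L\sum_{t=1}^Le((h+t)\theta).$$
There are a mixing automorphism $T'$ of a space $(X',\mu')$, disjoint sets $T'^nE_i$
$(i\in\Z/r\Z$, $0\le n<h)$ of measure $b$, and a linear isometry
$\J:L_2(\T,\C^r)\to L_2^0(X')$ such that
$$T'\J F=\J(e(\theta)F),\qquad\overline{\J F}=\J F^\dagger.$$
Moreover, if $g=\sum_{i}\sum_{0\le n<h}w_i(n){\bf 1}_{T'^nE_i}$ and
$F=\big(\sqrt b\sum_nw_i(n)e(-n\theta)\big)_i$, then}
$$\|g-\J F\|^2\le2\int|\psi|\,|F|^2\,d\theta.$$

{\it Proof.} Take the Bernoulli shift whose symbols $(i,t)$ are uniform in
$\Z/r\Z\times\{1,\dots,L\}$. Let $T'$ be the integral automorphism over it with height
$h+t$, where $(i,t)$ is the zeroth symbol. Let $E_i$ be the part of the base with given
$i$. Then $T'$ is the shift of a finite irreducible aperiodic Markov chain, so it is mixing.

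Let $u_n$ be the probability that a point of the base is in the base at time $n$. Then
$\mu'(E_i\cap T'^nE_k)=bu_{|n|}/r$ for $n\ne0$, and
$\sum_{n\ge0}u_nz^n=(1-L^{-1}\sum_tz^{h+t})^{-1}$ for $|z|<1$. We have $|\psi|<1$ on
$\T\setminus\{0\}$. By Abel summation, the measure with Fourier coefficients $u_{|n|}$ has
on this set the density
$$\varsigma={\rm Re}\,\frac{1+\psi}{1-\psi}=\frac{1-|\psi|^2}{|1-\psi|^2}
\ge(1-|\psi|)^2>0.$$
Let $\Pi$ be the $r\times r$ matrix with all entries $1/r$, and put
$\Sigma={\rm Id}-\Pi+\varsigma\Pi$. Define $g$ and $F$ as in the statement, but for
arbitrary finitely supported sequences $w_i$ on $\Z$. Subtracting the mean of $g$ removes
exactly the atom at 0 of its spectral measure. Therefore
$\|g-\int g\|=\|\Sigma^{1/2}F\|$.

Since $\Sigma$ is invertible almost everywhere, the functions $\Sigma^{1/2}F$ are dense in
$L_2(\T,\C^r)$. So the formula $\J(\Sigma^{1/2}F)=g-\int g$ defines an isometry. It
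intertwines $e(\theta)$ with $T'$, and it respects conjugation because $\Sigma$ is real and
even. If the $w_i$ are supported in $[0,h)$, then $\|g\|=\|F\|$ and
$$\langle g,\J F\rangle=\langle\Sigma^{1/2}F,F\rangle\ge\int(1-|\psi|)|F|^2\,d\theta.$$
The required inequality follows. \hfill$\square$

\section{How to obtain conditions (C1)--(C3)}

Give the set of mixing automorphisms of $X$ the leash topology. A basic neighbourhood of
$T$ is specified by a finite partition $\PP$ and $\eps>0$. It consists of the $T'$ with
\begin{equation}\label{leash}
\sup_{n\in\Z}|\mu(T'^nA\cap A')-\mu(T^nA\cap A')|<\eps\qquad(A,A'\in\PP).
\end{equation}
This topology is completely metrizable and finer than the weak topology [T1].

Let $\mathcal X$ be the set of pairs $(T,(f_j))$, with $T$ mixing, that satisfy (C1) for
some $\sigma$, possibly zero. Given $\langle T^nf_j,\bar f_k\rangle=0$, condition (C1) says
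that
$\langle T^nf_j,f_k\rangle=\delta_{jk}e(n(\omega_j-\omega_1))\langle T^nf_1,f_1\rangle$.
So $\mathcal X$ is closed in the product of the leash topology and the norm topologies. It
is therefore a non-empty Baire space. The measure $\sigma$ depends weakly continuously on
the point of $\mathcal X$.

For a finite partition $\PP$, a map $\phi\in\Phi\setminus\{\rm id\}$ and $\eps>0$, let
$O(\PP,\phi,\eps)\subset\mathcal X$ be defined by three requirements.

\smallskip
1. For each $A\in\PP$, the distance from ${\bf 1}_A-\mu(A)$ to the span of all
$T^nf_j,T^n\bar f_j$ is less than $\eps$.

2. There is a continuous $u:\T\to[0,1]$ with $\int(1-u)\,d\sigma<\eps$ and
$\int u\,d\phi_*\sigma<\eps$.

3. If $mm(U)<\infty$, there are $mm(U)$ disjoint $T$-towers such that each $A\in\PP$
differs from a union of their levels by a set of measure less than $\eps$.

\medskip
{\bf LEMMA 7.} {\it The set $O(\PP,\phi,\eps)$ is open and dense in $\mathcal X$.}
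\medskip

{\it Proof.} Requirements 1 and 2 are clearly open. Under a weakly small change of $T$ the
levels of given towers move little, and they become disjoint again once small sets are
removed from the bases. So requirement 3 is open too.

To prove density, fix $(T,(f_j))\in\mathcal X$ and finitely many indices $j=1,\dots,d$. We
are free to refine $\PP$, since the errors in 1--3 and in (\ref{leash}) will be made
arbitrarily small. So, given $\eps'>0$, assume that
$\|f_j-\E(f_j|\PP)\|<\eps'$ for $j\le d$. For each large prime $L$ we construct
$(T',(f_j'))\in\mathcal X$ for which these errors are $o(1)$ as $L\to\infty$, and
$\|f'_j-f_j\|\le2\eps'+o(1)$ for $j\le d$. This is sufficient.

Write $\phi(\theta)=\pm\theta+\gamma$. For large primes $L$ we have $L\gamma\ne0$ if
$\gamma\ne0$, and $L\omega_j\ne L\omega_k$ if $\omega_j\ne\omega_k$, $j,k\le d$.

{\bf Step 1. A white family.} Let $\mathcal E$ be the span of the functions
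${\bf 1}_A-\mu(A)$, $A\in\PP$, and $f_j,\bar f_j$, $j\le d$. By (C1), the Gram matrix of
the vectors $e(-t\omega_j)T^tf_j$, $0\le t<L$, does not depend on $j$. Orthonormalizing
them in the same way for all $j$ gives functions $Z_{j,l}$ and numbers $k_l(t)$ with
\begin{equation}\label{gram}
T^tf_j=e(t\omega_j)\sum_lk_l(t)Z_{j,l}\qquad(j\le d,\ 0\le t<L).
\end{equation}
By (C1) this family is white.

The orthogonal complement of all $Z_{j,l},\bar Z_{j,l}$ in $L_2^0$ is infinite-dimensional
and closed under conjugation. Using real orthonormal functions $w,w',\dots$ from it, adjoin
functions of the form $(w+\sqrt{-1}\,w')/\sqrt2$, equally many for each $j$. We obtain a
non-empty white family $Z_{j,l}$, $j\le d$, $l\le l_0$, which together with its conjugates
spans a space containing $T^t\mathcal E$ for $0\le t<L$. Put $k_l=0$ for the new $l$. With
$\nu$ running over the symbols $\pm(j,l)$, write
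\begin{equation}\label{coef}
T^tg=\sum_\nu g_\nu(t)Z_\nu\quad(g\in\mathcal E,\ 0\le t<L),\qquad
\hat g_\nu(\theta)=\sum_{t=0}^{L-1}g_\nu(t)e(-t\theta).
\end{equation}
Let $X_0$ be a set of full measure on which (\ref{coef}) holds pointwise for all
$g={\bf 1}_A-\mu(A)$.

{\bf Step 2. The words.} Put $r=mm(U)$ if this number is finite, and $r=d$ otherwise.
Choose $c(j)\in\Z/r\Z$ so that the pairs $(\omega_j,c(j))$, $j\le d$, are distinct. Choose
points $\tau_{l,i}\in\T$ ($l\le l_0$, $i\in\Z/r\Z$) in distinct cosets of $\Gamma$, and put
$$\beta^i_{j,l}=L\omega_j+\tau_{l,\,i+c(j)}.$$
For fixed $i$ these points are distinct. Let $B$ consist of all $\beta^i_{j,l}$,
$\tau_{l,i}$ and $\tau_{l,i}-L\gamma$.

Apply Lemma 5 on $X_0$ with precision $\eps_L$. We choose $\eps_L$ after all the data
above, so small that every error below that tends to zero with $\eps_L$ is less than $1/L$.
We get $P$, $q$ and, for each $i$, a word $(x^i_s)_{s<P}$ corresponding to the shifts
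$\beta^i_{j,l}$. Let $W^i_\nu$ be its polynomials; note that
$W^i_{-\nu}=(W^i_\nu)^\dagger$. Choose functions $V^i_\nu$ with
$$|V^i_{j,l}|=q(\cdot-\beta^i_{j,l}),\qquad V^i_{-\nu}=(V^i_\nu)^\dagger,\qquad
\|V^i_\nu-W^i_\nu\|_2<\eps_L.$$
Form the vector functions $V_\nu=r^{-1/2}(V^i_\nu)_i$ and $W_\nu=r^{-1/2}(W^i_\nu)_i$. By
Lemma 5(a), for fixed $i$ the $V^i_\nu$ have disjoint supports. Hence, almost everywhere,
\begin{equation}\label{orth}
V_\nu(\theta)\perp V_{\nu'}(\theta)\ \mbox{ in }\C^r\quad(\nu\ne\nu'),\qquad
|V_{j,l}(\theta+L\omega_j)|^2=\frac1r\sum_iq(\theta-\tau_{l,i})^2.
\end{equation}
For $g\in\mathcal E$ put $\Psi g(\theta)=L^{-1/2}\sum_\nu\hat g_\nu(\theta)V_\nu(L\theta)$.
By (\ref{orth}),
$$\langle e(n\theta)\Psi g,\Psi g'\rangle=\frac1L\sum_{\nu,t,t'}
g_\nu(t)\overline{g'_\nu(t')}\int e((n-t+t')\theta)\,|V_\nu(L\theta)|^2\,d\theta.$$
The integral is 1 if $t-t'=n$. Otherwise its modulus is less than $\eps_L$, by Lemma 5(b).
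So the right side equals $(1-|n|/L)_+\langle T^ng,g'\rangle$, up to an error at most
$L\eps_L\|g\|\|g'\|$. Since $T$ is mixing,
\begin{equation}\label{corr}
\sup_n\big|\langle e(n\theta)\Psi g,\Psi g'\rangle-\langle T^ng,g'\rangle\big|=o(1)
\qquad(g,g'\in\mathcal E).
\end{equation}

{\bf Step 3. The automorphism.} Apply Lemma 6 with $h=PL$. Let $T'$ be the direct product
of the resulting automorphism with a Bernoulli shift. It is mixing, and the towers and $\J$
lift to the product. The towers have total measure $brh\ge1-1/P$.

For $g\in\mathcal E$ let $g^\circ$ be equal to $\sum_\nu g_\nu(t)Z_\nu(x_s^i)$ on the level
$T'^{sL+t}E_i$ ($0\le s<P$, $0\le t<L$), and to zero outside the towers. The map
$g\mapsto g^\circ$ is linear. The function $F$ that corresponds to $g^\circ$ in Lemma 6 is
$$\sqrt{brh}\;L^{-1/2}\sum_\nu\hat g_\nu(\theta)W_\nu(L\theta),$$
so $\|F-\Psi g\|=o(1)$. By (\ref{corr}) and mixing,
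$$\int|\psi|^2|\Psi g|^2\,d\theta
=L^{-2}\sum_{t,t'=1}^L\langle e((t-t')\theta)\Psi g,\Psi g\rangle=o(1).$$
Lemma 6 and the Cauchy--Schwarz inequality now give
\begin{equation}\label{close}
\|g^\circ-\J\Psi g\|=o(1).
\end{equation}
In particular $\int g^\circ=o(1)$ and $\|g^\circ\|=\|g\|+o(1)$.

For $A\in\PP$ let $A^\circ$ be the union of the levels $T'^{sL+t}E_i$ with
$T^tx^i_s\in A$. These sets are disjoint. On the towers,
$({\bf 1}_A-\mu(A))^\circ={\bf 1}_{A^\circ}-\mu(A)$. Hence $A^\circ$ has measure
$\mu(A)+o(1)$. We can therefore identify the space of $T'$ with $X$ so that
$\mu(A\triangle A^\circ)=o(1)$ for all $A\in\PP$.

Requirement 3 now holds with error $o(1)$. For $\PP$-measurable $g\in\mathcal E$ we have
$\|g^\circ-g\|=o(1)$. So (\ref{corr}) and (\ref{close}) give (\ref{leash}) with error
$o(1)$. Taking $g=\E(f_j|\PP)$, we also get
\begin{equation}\label{fj}
\|f_j^\circ-f_j\|\le\|(f_j-g)^\circ\|+\|g^\circ-g\|+\|g-f_j\|\le2\eps'+o(1).
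\end{equation}

{\bf Step 4. The functions.} Let $K_l(\theta)=\sum_tk_l(t)e(-t\theta)$ if this polynomial
is not identically zero, and $K_l=\eps_L$ otherwise. Thus $K_l\ne0$ almost everywhere. For
$j\le d$ put
$$F_j(\theta)=L^{-1/2}\sum_lK_l(\theta-\omega_j)V_{j,l}(L\theta),\qquad f'_j=\J F_j.$$
By (\ref{gram}), $\|F_j-\Psi f_j\|^2\le l_0\eps_L^2$. So (\ref{close}) and (\ref{fj}) give
$\|f'_j-f_j\|\le2\eps'+o(1)$.

By (\ref{orth}), the $2d$ functions $F_j,F_j^\dagger$ are pointwise orthogonal, and
$$\rho(\theta):=|F_j(\theta+\omega_j)|^2
=\frac1{rL}\sum_{l,i}|K_l(\theta)|^2\,q(L\theta-\tau_{l,i})^2$$
does not depend on $j$. Hence (C1) holds exactly for $j,k\le d$, with
$d\sigma'=\rho\,d\theta$.

For $j>d$ we use the Bernoulli factor. It carries zero-mean functions $e_j$ such that all
$T'^ne_j,T'^n\bar e_j$ are orthonormal. Let $f'_j$ be a vector with spectral density
$\rho(\theta-\omega_j)$ in the cyclic space of $e_j$. Then $(T',(f'_j))\in\mathcal X$.

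The function $\rho\circ\phi$ vanishes outside the supports of the functions
$q(\pm L\theta-(\tau_{l,i}-L\gamma))$, where the sign is that of $\phi$. If the sign is
plus, then $L\gamma\in\Gamma\setminus\{0\}$, so $\tau_{l,i}-L\gamma$ differs from every
$\tau_{l',i'}$. For either sign, Lemma 5(a) gives $\rho\cdot(\rho\circ\phi)=0$. Thus
$\sigma'\perp\phi_*\sigma'$, and requirement 2 holds.

It remains to check requirement 1. The closed span of the functions $e(n\theta)F_j$
consists of all square-integrable products of $F_j$ with scalar functions. For fixed $j$
the $V_{j,l}$ have disjoint supports, by Lemma 5(a), and $K_l\ne0$ almost everywhere. So
this span contains $V_{j,l}(L\theta)$ multiplied by any trigonometric polynomial. The same
holds for $F_j^\dagger$ and $V_{-(j,l)}$. Hence $\J\Psi g$ lies in the closed span of the
$T'^nf'_j$ and $T'^n\bar f'_j$ for every $g\in\mathcal E$. For $g={\bf 1}_A-\mu(A)$ we have
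$\|g-\J\Psi g\|=o(1)$ by Step 3. The lemma is proved. \hfill$\square$
\medskip

{\it Proof of the Theorem.} By Lemma 1 we may assume that $U$ is diagonal. Let $\PP_k$ be
a refining sequence of finite partitions generating the measure algebra. By Lemma 7 and
Baire's theorem, some $(T,(f_j))\in\mathcal X$ belongs to all the sets
$O(\PP_k,\phi,1/l)$, where $k,l\in\N$ and $\phi\in\Phi\setminus\{\rm id\}$. Then $T$ is
mixing and (C1) holds. Requirement 1 gives (C2), and requirement 2 gives (C3). By Lemma 2,
$\M(T^n)=\M(U^n)$ for all $n$. Requirement 3 gives $\Rank(T)\le mm(U)$, and Chacon's
inequality gives $\Rank(T)\ge mm(T)=mm(U)$. \hfill$\square$

\section{Maximal and homogeneous multiplicities of the powers}

Questions about the multiplicities of powers are now reduced to counting eigenvalues of
diagonal operators.

\medskip
{\bf THEOREM 8.} {\it For a sequence of positive integers $m(n)$ the following are
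equivalent:

{\rm(a)} $m(n)\le m(kn)\le k\,m(n)$ for all $k,n\in\N$;

{\rm(b)} $m(n)=mm(U^n)$ for some unitary operator $U$ and all $n$;

{\rm(c)} $m(n)=mm(T^n)$ for some mixing automorphism $T$ of rank $m(1)$ and all $n$.}
\medskip

{\it Proof.} Conditions (b) and (c) are equivalent by the Theorem. In the notation of
Lemma 1, $M_{kn}$ is a sum of $k$ rational translates of $M_n$, so (b) implies (a).

Assume (a). Take points $\theta_N\in\T$, $N\in\N$, in distinct cosets of $\Q/\Z$. Let $U$
be diagonal with entries
$$e(\theta_N+s/N),\qquad N\in\N,\quad 0\le s<m(N).$$
Entries with different $N$ have different $n$-th powers. Put $d=\gcd(n,N)$. Two entries
with the same $N$ have equal $n$-th powers exactly when $s\equiv s'\pmod{N/d}$. So the
largest multiplicity in the $N$-th block of $U^n$ is
$$\lceil m(N)\,d/N\rceil\le m(d)\le m(n),$$
with equality for $N=n$. \hfill$\square$

\medskip
{\bf THEOREM 9.} {\it Let $r\in\N$. For each prime $p$ and each $k\ge1$ let $d_{p,k}$ be
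any integer in $[1,p]$. Then there is a mixing automorphism $T$ of rank $r$, all of whose
powers have homogeneous spectrum, with}
$$hm(T^n)=r\prod_{(p,k):\ p^k\mid n}d_{p,k}.$$

{\it Proof.} Every element of $\Q/\Z$ is uniquely a finite sum $\sum s_{p,k}p^{-k}$ with
digits $0\le s_{p,k}<p$. Let $U$ have the eigenvalue $e(\omega)$, with multiplicity $r$,
for each $\omega$ whose digits satisfy $s_{p,k}<d_{p,k}$. We have $n\omega=n\omega'$
exactly when the digits of $\omega$ and $\omega'$ agree at all places $(p,k)$ with
$p^k\nmid n$. So $hm(U^n)$ has the stated value, and the Theorem applies. \hfill$\square$

\medskip
{\bf Concluding remarks. 1.} Take $r=1$ in Theorem 9, and let all $d_{p,k}$ not mentioned
below be 1. We obtain mixing rank-one automorphisms with the following behaviour.

If $d_{p,1}=p$ on a given set of primes, we get the sequences $hm(T^n)$ of
[R1, Theorem 7].

If $d_{p,n+1}=p$ for one pair $p,n$, then $mm(T^{p^n})=1$ and $mm(T^{p^{n+1}})=p$. This
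solves [R1, Problem 5.1] for every prime $p$ and every $n$.

If $d_{p,1}=2$ on a sufficiently sparse infinite set of primes, then $mm(T^n)$ is unbounded
but stays below any prescribed function $\varphi(n)\ge1$ that tends to infinity. This
solves [R1, Problem 5.2], where the bound $\ln\ln n+{\rm Const}$ was requested.

If $d_{p,k}=p$ for all $p,k$, then $hm(T^n)=n$. If this holds for one prime $p$ and all
$k$, the values of $hm(T^n)$ are $1,p,p^2,\dots$. These are the two mixing examples
requested at the end of [R1]. The first, without the rank, also follows from [O1].

\medskip
{\bf 2.} The equality $\Rank(T)=mm(U)$ cannot be extended to all powers, even if mixing is
dropped. Suppose that $T^2$ has rank one. By King's theorem [K], every automorphism
commuting with a rank-one automorphism is a weak limit of its powers. So $T^{2k_i-1}\to{\rm Id}$
for some integers $k_i$. Along a subsequence, $e((2k_i-1)\theta)\to1$ on a set carrying the
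spectral type of $T$. This set is disjoint from its translates by $1/4$, $1/2$ and $3/4$.
Hence $mm(T^4)=mm(T)=1$. Thus any $T$ with $mm(T^2)=1$ and $mm(T^4)=2$, as in Remark 1, has
$\Rank(T^2)>mm(T^2)$. We do not determine the possible sequences $\Rank(T^n)$, and we do
not treat flows ([R1, Problems 5.3 and 5.4]).

\begin{center}
{\bf References}
\end{center}

{\bf [Ag]} O. N. Ageev. The homogeneous spectrum problem in ergodic theory. Invent. Math.
160 (2005), 417--446.

{\bf [B]} A. I. Bashtanov. Generic mixing is rank-1. arXiv:1203.6430.

{\bf [Ch]} R. V. Chacon. Approximation and spectral multiplicity. In: Contributions to
Ergodic Theory and Probability, Lecture Notes in Math. 160, Springer, 1970, 18--27.

{\bf [D1]} A. I. Danilenko. New spectral multiplicities for mixing transformations.
arXiv:0908.1640.

{\bf [D2]} A. I. Danilenko. A survey on spectral multiplicities of ergodic actions. Ergodic
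Theory Dynam. Systems 33 (2013), 81--117.

{\bf [K]} J. King. The commutant is the weak closure of the powers, for rank-1
transformations. Ergodic Theory Dynam. Systems 6 (1986), 363--384.

{\bf [O1]} OpenAI. A smooth three-torus diffeomorphism with simple Lebesgue spectrum.
Preprint, September 2026, github.com/openai/math.

{\bf [O2]} OpenAI. Asymptotically minimal maxima of real Littlewood polynomials. Preprint,
September 2026.

{\bf [Or]} D. S. Ornstein. On the root problem in ergodic theory. Proc. Sixth Berkeley
Symp. Math. Statist. Probab., vol. II, 1972, 347--356.

{\bf [PS]} N. Pippenger, J. Spencer. Asymptotic behavior of the chromatic index for
hypergraphs. J. Combin. Theory Ser. A 51 (1989), 24--42.

{\bf [R1]} V. V. Ryzhikov. Spectral multiplicity for powers of weakly mixing automorphisms.
Sb. Math. 203:7 (2012), 1065--1076. Theorems and problems are numbered as in
arXiv:1102.3068.

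{\bf [R2]} V. V. Ryzhikov. On spectral multiplicities of Gaussian actions. arXiv:1406.3321.

{\bf [T1]} S. V. Tikhonov. A complete metric in the set of mixing transformations. Sb. Math.
198:4 (2007), 575--596.

{\bf [T2]} S. V. Tikhonov. Mixing transformations with homogeneous spectrum. Sb. Math.
202:8 (2011), 1231--1252.

\end{document}
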